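\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Pd}{\mathbb{P}}
\newcommand{\Ed}{\mathbb{E}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Non-universal exponents for loop clusters]{Non-universal critical exponents for Markovian loop clusters in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
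We consider the clusters of a Poissonian ensemble of random walk loops on $\ZZ^5$, where vertices at distance at most $L$ are neighbours. We determine five critical exponents up to an error which vanishes as $L\to\infty$. At the threshold, the one-arm probability, the two-point function summed over a ball and the tail of the cluster volume behave like $R^{-2}$, $R$ and $m^{-2/3}$. Near the threshold, the mean cluster size and the percolation probability behave like $(\alpha_c-\alpha)^{-1}$ and $(\alpha-\alpha_c)^2$. In particular the transition is sharp. We also show that, for each large $L$, the error in the first three exponents is not zero. Critical loop percolation on the Cayley graphs of $\ZZ^5$ therefore has infinitely many universality classes, different from that of the metric graph loop soup.
\end{abstract}
\maketitle

\section*{Introduction}
A Poissonian ensemble of Markov loops of intensity $\alpha$ (see \cite{LW,LJ}) splits the vertices of a graph into clusters. Le Jan and Lemaire \cite{LJL} studied these clusters both as a coalescent process and as a percolation model. On $\ZZ^d$ with $d\geq3$ and no killing, the percolation threshold $\alpha_c$ is positive and finite \cite{CS,Lupu}, and the supercritical phase is described in \cite{Chang}. For $d\geq5$, precise estimates are available as long as the mean cluster size is finite \cite{CS,Vogel}. Chang and Sapozhnikov \cite{CS} conjectured that it is finite for every $\alpha<\alpha_c$. This has been proved on regular trees \cite{MS,BDKM}, where the near-critical exponents are also known \cite{MS}.

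On Euclidean lattices, critical exponents have been computed for the metric graph version of the model. Its threshold is $1/2$, and at this intensity its clusters are the sign clusters of the Gaussian free field \cite{Lupu,CDL,DPR,CD}. Discrete loops have a larger threshold for $d\geq 5$ \cite{BDKM}, so this tool does not apply to them. Universality would suggest that they have the same exponents, or at least that their exponents depend only on the dimension and on the rate of decay of correlations (see \cite{CDPR} for this picture in related models).

We show that neither statement holds in dimension five: the exponents change with the generating set of $\ZZ^5$. The heuristic reason is the following. A vertex lies on a loop longer than $t$ with probability of order $t^{-3/2}$. On a spread-out lattice, a critical cluster resembles a branching process with this offspring tail, and such a cluster has dimension $3$. This is exactly the dimension at which a subset of $\ZZ^5$ begins to be hit by random walks. Each scale then contributes a small correction, and these corrections add up to a change of exponent.

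The main theorem is stated in Section 1. Section 2 introduces test walks, which we use to measure clusters in place of their volume. The proof occupies the three remaining sections.
\begin{itemize}
\item In Section 3 the loops are added in order of increasing length. We obtain nearly matching differential inequalities for the resulting coalescent process. Differentiating moments with respect to a cut-off, and bounding the derivative from below by the Harris inequality, is the method of Hutchcroft for hierarchical and long-range percolation \cite{H1,H2}; see also \cite{AN}. Here the weight of a cluster has to be changed at each scale.
\item In Section 4 we show that a certain branching number stays close to $1$ at all scales when $\alpha=\alpha_c$. We also bound the scale at which it moves away from $1$ when $\alpha\neq\alpha_c$.
\item In Section 5 we deduce the exponents and prove that they differ from their limiting values. Polynomial gains due to the capacity of clusters were found earlier in the subcritical phase in dimension three \cite{CS,Gao}. There, Gao \cite{Gao} showed that the one-arm exponent of the Brownian loop soup is strictly monotone in the intensity.
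\end{itemize}

\section{Setting}
\subsection{Loop clusters on spread-out lattices}
Let $\mathcal G_L$ be the graph with vertex set $\ZZ^5$ in which $x$ and $y$ are neighbours if $0<\|x-y\|_\infty\leq L$. It has unit conductances and no killing. Let $p_t(x)$ be the probability that the simple random walk on $\mathcal G_L$ goes from $0$ to $x$ in $t$ steps. A based loop $\ell=(\ell(0),\ldots,\ell(t-1))$ of length $t\geq2$ has weight
\[\mu(\ell)=\frac1t\prod_{i=0}^{t-1}p_1\big(\ell(i+1)-\ell(i)\big),\qquad \ell(t)=\ell(0).\]
Let $\Lc_\alpha$ be a Poisson point process with intensity $\alpha\mu$. Forgetting the base points gives the loop ensemble of \cite{LJL} and does not change the clusters. In set operations, a path is identified with its set of vertices.

For $A\subset\ZZ^5$, let $\Cc(A)$ be the union of the clusters meeting $A$. We write $A\lr A'$ if $\Cc(A)$ meets $A'$, and $\Bb_R$ for the Euclidean ball of $\ZZ^5$ with centre $0$ and radius $R$. Set
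\[\theta(\alpha)=\Pd_\alpha(|\Cc(0)|=\infty),\quad \chi(\alpha)=\Ed_\alpha|\Cc(0)|,\quad \alpha_c=\inf\{\alpha:\theta(\alpha)>0\}.\]
The loops of length two form a Bernoulli percolation \cite{LJL}, so $\alpha_c<\infty$.

\subsection{Critical behaviour}
\begin{theorem}\label{main}
For every $\eps>0$ there exists $L_0$ with the following property. For every $L\geq L_0$ there are $\zeta_L>0$ and $c,C\in(0,\infty)$ such that on $\mathcal G_L$, for all $R,m\geq1$,
\begin{align}
cR^{-2+\zeta_L}&\leq\Pd_{\alpha_c}(\Cc(0)\not\subset\Bb_R)\leq CR^{-2+\eps},\label{arm}\\
cR^{1+\zeta_L}&\leq\sum_{x\in\Bb_R}\Pd_{\alpha_c}(0\lr x)\leq CR^{1+\eps},\label{two}\\
cm^{-2/3+\zeta_L}&\leq\Pd_{\alpha_c}(|\Cc(0)|\geq m)\leq Cm^{-2/3+\eps},\label{vol}
\end{align}
and for all $0<a\leq1$,
\begin{align}
ca^{-1}&\leq\chi(\alpha_c-a)\leq Ca^{-1-\eps},\label{chi}\\
ca^{2+\eps}&\leq\theta(\alpha_c+a)\leq Ca^{2-\eps}.\label{theta}
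\end{align}
\end{theorem}

\begin{corollary}\label{cor}
There are integers $L_1<L_2<\cdots$ and positive reals $\gamma_i$ such that each of the quantities in \eqref{arm}, \eqref{two} and \eqref{vol} for $\mathcal G_{L_{i+1}}$, divided by the same quantity for $\mathcal G_{L_i}$, is $O(R^{-\gamma_i})$ (respectively $O(m^{-\gamma_i})$).
\end{corollary}
\begin{proof}
Given $L_i$, apply Theorem \ref{main} with $\eps=\zeta_{L_i}/2$ to choose $L_{i+1}$.
\end{proof}

\begin{remark}\
\begin{itemize}
\item[(i)] On the metric graph of $\mathcal G_L$ at intensity $1/2$, the two-point function is $\frac2\pi\arcsin(G(0,x)/G(0,0))$, where $G$ is the Green's function \cite{Lupu}. Its sum over $\Bb_R$ is of order $R^2$ for every $L$. By \eqref{two}, the discrete model on the same graph has a different exponent when $L$ is large.
\item[(ii)] Estimate \eqref{chi} proves the sharpness conjectured in \cite{CS}, for the graphs $\mathcal G_L$ with $L$ large.
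\item[(iii)] For Bernoulli percolation, $\theta$ grows at least linearly above the threshold and the volume exponent is at most $1/2$ \cite{AB}. Both bounds fail here. In particular $\theta$ is differentiable at $\alpha_c$.
\item[(iv)] We do not prove that the exponents exist as limits for fixed $L$, and Corollary \ref{cor} does not require it. The nearest-neighbour lattice is not covered.
\end{itemize}
\end{remark}

Until the end of Section 4, $c$ and $C$ denote positive absolute constants, and any dependence is shown by a subscript. We write $f\asymp g$ if $cg\leq f\leq Cg$. The range $L$ is always larger than an absolute constant.

\subsection{Chains and correlation inequalities}
A \emph{chain} from $x$ to $z$ is a sequence $x=x_0,\ell_1,x_1,\ldots,\ell_m,x_m=z$, with $m\geq0$, of distinct vertices and distinct points of the Poisson process, such that $\ell_i$ visits $x_{i-1}$ and $x_i$. Its \emph{diameter} is that of the union of its loops. Its \emph{radius} is the largest distance from $x$ to a vertex of this union. Both are $0$ if $m=0$. Two vertices are connected if and only if a chain joins them.

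We use the Harris inequality and the Mecke and Russo formulas for Poisson processes \cite{LP}. We also use the BK inequality \cite{vdB}: the probability that two increasing events occur on disjoint sets of loops is at most the product of their probabilities. Two further standard facts hold for every translation-invariant Poisson loop set.
\begin{itemize}
\item[(D)] Given a finite set $\Cc(A)$ and the loops it contains, the other loops form the Poisson process restricted to the loops avoiding $\Cc(A)$. Hence $\Cc(A_1\cup\cdots\cup A_q)$ is stochastically dominated by the union of the sets $\Cc(A_i)$ taken in independent copies of the process.
\item[(P)] Suppose that the mean cluster size is $\chi$. Add an independent Poisson loop set for which the intensity of the loops visiting $0$ and $z$, summed over $z\neq0$, is at most $j<1/\chi$. Then the new mean cluster size is at most $\chi/(1-j\chi)$. This follows from the Mecke formula and the BK inequality, by cutting a chain at the added loops.
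\end{itemize}
The loops of length $t$ visiting $0$ and $z\neq0$ have intensity at most
\begin{equation}\label{J}
J_t(z)=\alpha\sum_{i=1}^{t-1}p_i(z)p_{t-i}(z),\qquad\text{and}\qquad \sum_zJ_t(z)=\alpha(t-1)p_t(0).
\end{equation}
Set $B=\sum_{t\geq2}(t-1)p_t(0)$. It follows from (P) that
\begin{equation}\label{easy}
\alpha_c\geq\frac1B,\qquad\chi(\alpha_c-a)\geq\frac1{aB},\qquad\chi(\alpha_c)=\infty.
\end{equation}

\section{Test walks}
Set $v_t=L^{-5}t^{-5/2}$. Lemma \ref{walk} in the appendix gives
\begin{equation}\label{heat}
\sup_xp_t(x)\leq Cv_t\quad(t\geq1),\qquad p_t(0)\geq cv_t\quad(t\geq2).
\end{equation}
It also gives a local limit theorem which is uniform in $L$, and moment bounds for the diameters of walks and bridges. In particular $B\asymp L^{-5}$.

A \emph{test walk} with $n$ points is a walk $X=X[0,n)=(X_0,\ldots,X_{n-1})$ started at $0$ and independent of the loops. We write $X'$ for an independent copy.

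\subsection{Sizes}
A \emph{size} is a function $H$ from the finite subsets of $\ZZ^5$ to $[0,\infty)$ which is translation invariant, non-decreasing and subadditive, with $H(\emptyset)=0$.

\begin{lem}\label{kac}
For every size $H$ and every integer $m\geq 1$, $\Ed[H(X)^m]\leq m!\,(\Ed H(X))^m$.
\end{lem}
\begin{proof}
This is a variant of Kac's moment bound. Let $T$ be the first $i$ such that $H(X[0,i])>x$. If $H(X)>x+y$, then $T<n$ and $H(X[T,T+n))>y$. By the strong Markov property,
\[\Pd(H(X)>x+y)\leq\Pd(H(X)>x)\,\Pd(H(X)>y).\]
Multiplying by $mx^{m-1}$ and integrating over $x,y\geq0$ gives $\Ed[H(X)^{m+1}]\leq(m+1)\Ed[H(X)^m]\,\Ed H(X)$.
\end{proof}
By the Cauchy--Schwarz inequality it follows that, for $A\geq1$,
\begin{equation}\label{confine}
\Ed\big[H(X);\ \diam X>AL\sqrt n\big]\leq \frac CA\,\Ed H(X).
\end{equation}

For a finite set $K$, the map $\Gamma\mapsto|K-\Gamma|$ is a size; it counts the translates of $\Gamma$ which meet $K$. The \emph{weight} of $K$ at scale $n$ is
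\[w_n(K)=\Ed|K-X[0,n)|=\sum_y\Pd(X[0,n)+y\text{ meets }K).\]
The map $w_n$ is also a size, and $w_n(K)\geq w_1(K)=|K|$. By time reversal,
\[w_{n+1}(K)-w_n(K)=\sum_{x\in K}\Pd(x+X_i\notin K\text{ for }1\leq i\leq n).\]
These increments are non-increasing, so $w_n(K)/n$ is non-increasing in $n$. In the other direction, for integers $q\geq 1$ and $1\leq g\leq n$,
\begin{equation}\label{additive}
w_{qn}(K)\geq q\Big(1-\frac{g-1}n\Big)w_n(K)-Cq^2v_g\,w_n(K)^2.
\end{equation}
To see this, apply the Bonferroni inequality to the paths $X[in,(i+1)n-g]$ for $0\leq i<q$. Each has $n-g+1$ points. Two of them are separated by at least $g$ steps, so by \eqref{heat} a pair contributes at most $Cv_gw_n(K)^2$.

\subsection{Pieces of a loop}
Let $k$ be a large integer. We write $\eps_k$ for a quantity which depends only on $k$ and tends to $0$ as $k\to\infty$. It will be enlarged a finite number of times in Sections 2 and 3.

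Let $\ell$ be a bridge of length $t$ from $0$ to $0$. A \emph{piece} of $\ell$ is its restriction to a time interval. The \emph{shape} of a piece is its sequence of increments. For pieces on disjoint intervals, with $m$ steps in total, the joint law of the shapes has density
\begin{equation}\label{density}
p_{t-m}(\text{sum of the $m$ increments})/p_t(0)
\end{equation}
with respect to that of independent walks.

\begin{lem}\label{pieces}
Assume that $n=1$ or $t>kn$, and consider pieces on disjoint intervals.
\begin{itemize}
\item[(i)] For at most four pieces with at most $n$ points each, the density \eqref{density} is at most $1+\eps_k$.
\item[(ii)] For two pieces $\ell^1,\ell^2$ with $n$ points each and for every size $H$,
\[\Ed[H(\ell^1)H(\ell^2)]\geq(1-\eps_k)(\Ed H(X))^2.\]
\end{itemize}
\end{lem}
\begin{proof}
There is nothing to prove if $n=1$. Otherwise $t>k$ and $m\leq4t/k$, and (i) follows from the local limit theorem. By the same theorem, the density is at least $1-\eps_k$ when both diameters are at most $k^{1/4}L\sqrt n$. Then (ii) follows from \eqref{confine}.
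\end{proof}

Thus the expectation of a product of powers of sizes of \emph{different} pieces is at most $1+\eps_k$ times the product of the expectations for test walks. If a piece occurs in several factors, H\"older's inequality and Lemma \ref{kac} give the same bound with $C$ in place of $1+\eps_k$. An extra factor $(\diam\ell)^2$ multiplies the bound by at most $CL^2t$.

\section{The coalescent process indexed by length}
\subsection{Definitions}
From now on $1/(2B)\leq\alpha\leq2/B$, so that $\alpha\asymp L^5$. Give each loop of length $t$ an independent birth time, uniform in $(t-1,t]$. For $s\geq1$, let $\Lc^s$ be the set of loops born by time $s$. In Sections 3 and 4, clusters and chains refer to $\Lc^s$. Put $t=\lceil s\rceil$ and
\[\lambda=\frac{\alpha p_t(0)}t,\qquad\beta(s)=t(t-1)\lambda,\qquad b(s)=\int_s^\infty\beta(s')\,ds'.\]
Then $b(1)=\alpha B$, and for $s>1$ we have $\beta\asymp s^{-3/2}$ and $b\asymp s^{-1/2}$. For increasing $f$, Russo's formula reads
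\begin{equation}\label{russo}
\frac d{ds}\Ed f(\Lc^s)=\lambda\sum_y\Ed\big[f(\Lc^s\cup\{\ell+y\})-f(\Lc^s)\big],
\end{equation}
where $\ell$ is an independent bridge of length $t$. Derivatives are taken at non-integer times.

Set $s_0=1$ and $s_r=k2^r$ for $r\geq1$. The interval $[s_r,s_{r+1})$ is called \emph{stage} $r$. During stage $r$, test walks have $n=2^r$ points. Thus $n\leq s<2kn$, and Lemma \ref{pieces} applies. Define
\begin{gather*}
W=w_n(\Cc(X)),\qquad S_m=\frac{\Ed[W^m]}{n^{m+1}},\qquad S=S_1=\frac1{n^2}\sum_y\Pd(X\lr X'+y),\\
\chi_s=\Ed|\Cc(0)|,\qquad\psi=\frac1n\Ed w_n(\Cc(0))=\frac1n\Ed|\Cc(X)|.
\end{gather*}
Let $\rho(A,A')$ be the largest radius of a chain from a point of $A$ to a point of $A'$, and $0$ if there is no such chain. The spatial extent of connections is measured by
\[Z=\frac1{n^2}\sum_y|y|^2\Pd(X\lr X'+y),\qquad Y=\frac1{n^2}\sum_y\Ed[\rho(X,X'+y)^2].\]
At time $1$ we have $S_m=\psi=\chi_s=1$ and $Y=Z=0$.

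Let $s_*=\sup\{s:\chi_s<\infty\}$. We only consider times $s<s_*$. At such times the loops have bounded diameter and $\sum_{|x|\geq R}\Pd(0\lr x)<1$ for some $R$. By Hammersley's argument with the BK inequality, the diameter of a cluster then has an exponential tail. All the above quantities are therefore finite, and absolutely continuous within each stage. If $s_*<\infty$, then $\chi_s\to\infty$ as $s\uparrow s_*$ by (P), and so does $S\geq\chi_s/n^2$.

\subsection{Upper bounds on the growth of clusters}
\begin{proposition}\label{upper}
There is an absolute constant $c_*>0$ such that, for large $k$ and with $V=Z+c_*Y$, the following inequalities hold within each stage:
\begin{gather*}
S'\leq(1+\eps_k)\beta S^2,\qquad\psi'\leq(1+\eps_k)\beta S\psi,\qquad\chi_s'\leq(1+\eps_k)\beta\psi^2,\\
S_2'\leq(1+\eps_k)\beta(3SS_2+tS^3),\\
S_3'\leq(1+\eps_k)\beta(4SS_3+3S_2^2+6tS^2S_2+t^2S^4),\\
V'\leq\beta S\big(\tfrac52V+CL^2tS\big).
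\end{gather*}
When $n$ is replaced by $2n$ at the end of a stage, $S$ and $\psi$ do not increase, and $S_2$, $S_3$, $V$ increase by at most $nS^2$, $3nSS_2$, $CL^2nS$ respectively.
\end{proposition}
\begin{proof}
Cut $\ell$ into $q=\lceil t/n\rceil$ consecutive pieces $\ell^i$ with at most $n$ points. If $n\geq2$, then $q\geq k$ and $\lambda q^2n^2\leq(1+\eps_k)\beta$. If $n=1$, then $\lambda q(q-1)=\beta$.

\emph{Moments.} Let $K=\Cc(X)$. A new loop changes $K$ only if it meets $K$. By \eqref{russo} and (D),
\[\frac d{ds}\Ed[W^m]\leq\lambda\,\Ed\Big[\sum_i|K-\ell^i|\,\Big(\big(W+\sum_jW_j\big)^m-W^m\Big)\Big].\]
Here, given $\ell$, the $W_j$ are independent of each other and of $K$, and $W_j$ has the law of $w_n(\Cc(\ell^j))$. By Minkowski's inequality, $\Gamma\mapsto\Ed[w_n(\Cc(\Gamma))^{l}]^{1/l}$ is a size for each $l\geq1$. Expand the power and apply Lemma \ref{pieces}(i) and the comment after it. For $m\leq3$, each monomial in the $W_j$ involves at most three of the $q$ values of $i$. Hence
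\[\frac d{ds}\Ed[W^m]\leq(1+\eps_k)\lambda q\,\Ed\big[W\big((W+W^{(1)}+\cdots+W^{(q)})^m-W^m\big)\big],\]
where the $W^{(j)}$ are independent copies of $W$. If $n=1$, then $q-1$ copies suffice, since one vertex of the loop is already in $K$. Expanding gives the bounds for $S$, $S_2$ and $S_3$. The same argument with $K=\Cc(0)$ gives those for $\psi$ and $\chi_s$.

\emph{Spatial extent.} For a finite set $\Gamma$, put
\begin{align*}
F(\Gamma)&=\sum_y\Pd(X+y\lr\Gamma),& F_1(\Gamma)&=\sum_y\Ed[(\diam X)^2;X+y\lr\Gamma],\\
H(\Gamma)&=\sum_y\Ed[\rho(X+y,\Gamma)^2],&\tilde H(\Gamma)&=\sum_y\Ed[\rho(\Gamma,X+y)^2].
\end{align*}
These are sizes. At an independent test walk, $F$ has mean $n^2S$, while $H$ and $\tilde H$ have mean $n^2Y$. By Lemma \ref{kac}, $F_1$ has mean at most $CL^2n^3S$. Let $x_i$ be the first point of $\ell^i$. The triangle inequality gives
\begin{equation}\label{diagonal}
\sum_y|y-x_i|^2\,\Pd(X+y\lr\ell^i\mid\ell)\leq3\big(H(\ell^i)+F_1(\ell^i)+(\diam\ell)^2F(\ell^i)\big).
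\end{equation}

In \eqref{russo}, keep the loop at the origin and sum over the positions $y,y'$ of both test walks. A new chain from $X+y$ to $X'+y'$ consists of a chain from $X+y$ to some $\ell^i$, the loop $\ell$, and a chain from some $\ell^j$ to $X'+y'$. These two chains have no loop in common, and $i\neq j$ if $n=1$. If their radii are $\rho_1$ and $\rho_2$, the squared radius of the new chain is at most
\[\rho_1^2+1.1\rho_2^2+C\big(|y-x_i|^2+(\diam X)^2+(\diam\ell)^2\big).\]
Moreover,
\[|y-y'|^2\leq1.1\,|(y-x_i)-(y'-x_j)|^2+C(\diam\ell)^2.\]
Apply the BK inequality to each term, using level sets for $\rho_1$ and $\rho_2$.

For $i\neq j$, use Lemma \ref{pieces}(i) and then expand the last square. The cross term vanishes because $\sum_yy\,\Pd(X+y\lr X')=0$. Such a pair therefore contributes at most
\[(1+\eps_k)n^4S(2.1Y+CZ+CL^2tS)\quad\text{and}\quad(1+\eps_k)n^4S(2.2Z+CL^2tS)\]
to $n^2Y'/\lambda$ and $n^2Z'/\lambda$ respectively. By \eqref{diagonal}, each of the $q$ pairs with $i=j$ contributes at most $Cn^4S(Y+L^2tS)$ to both. For large $k$ we obtain
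\[Y'\leq\beta S(2.2Y+C_1Z+CL^2tS),\qquad Z'\leq\beta S(2.3Z+\eps_kY+CL^2tS),\]
where $C_1$ is absolute. Take $c_*=1/(5C_1)$.

\emph{End of a stage.} We have $w_{2n}\leq2w_n$, so $\psi$ does not increase. By (D), $w_{2n}(\Cc(X[0,2n)))$ is dominated by $2(W^{(1)}+W^{(2)})$. This gives the claims on $S$, $S_2$ and $S_3$. For $Y$ and $Z$, sum over the four pairs of halves of the two test walks. Then $Y$ does not increase. Since $X_n$ is centred and independent of the shape of $X[n,2n)$, the increase of $Z$ is at most $CL^2nS$.
\end{proof}

\subsection{Lower bounds on the growth of clusters}
For $R\in(0,\infty]$, set
\[Q_R(m,m')=\sum_y\Pd\big(\text{a chain of diameter}\leq R\text{ joins }X[0,m)\text{ to }X'[0,m')+y\big).\]
This is symmetric in $m$ and $m'$. It equals $\Ed w_{m'}(K_m)$, where $K_m\subset\Cc(X[0,m))$ is the set of endpoints of such chains. Note that $\Ed[w_n(K_{qn})^2]\leq q^2\Ed[W^2]$. Applying \eqref{additive} with $g=\lceil n/k\rceil$ once in each variable, we get
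\begin{equation}\label{convert}
Q_R(qn,qn)\geq q^2(1-1/k)^2Q_R(n,n)-C_kq^4v_n\Ed[W^2].
\end{equation}

\begin{proposition}\label{lower}
Within each stage, $S'\geq\beta\big((1-\eps_k)S^2-C_kv_nS_3\big)$. At the end of a stage, $S$ decreases by at most $\eps_kS+C_kv_nnS_2$.
\end{proposition}
\begin{proof}
The second claim is \eqref{convert} with $q=2$ and $R=\infty$. For the first, let $K=\Cc(X)$ and $K^x=\Cc(X'+x)$. By \eqref{russo},
\begin{equation}\label{pivot}
n^2S'=\lambda\sum_{x,y}\Pd(K\cap K^x=\emptyset,\ \ell+y\text{ meets }K\text{ and }K^x).
\end{equation}
We now leave gaps between the pieces. Let $g=\lceil n/k\rceil$ and $q=\lfloor t/(n+g-1)\rfloor$. For $0\leq i<q$, let $\ell^i$ be the piece with $n$ points starting at time $i(n+g-1)$. Then $2\leq q\leq2k$ and $\lambda q(q-1)n^2\geq(1-\eps_k)\beta$. Both arcs between two pieces have at least $g$ steps. Hence, for $i\neq j$ and finite sets $A,A'$,
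\begin{equation}\label{sup}
\begin{split}
\sum_y\Pd(\ell^i+y\text{ meets }A,\ \ell^j+y\text{ meets }A')&\leq\frac{Cv_g^2}{p_t(0)}w_n(A)w_n(A')\\
&\leq C_kv_nw_n(A)w_n(A').
\end{split}
\end{equation}

Let $\mathcal N$ be the number of pairs $i\neq j$ such that $\ell^i+y$ meets $K$ and $\ell^j+y$ meets $K^x$. The sum in \eqref{pivot} is at least $\Sigma_1-\Sigma_2-q^2\Sigma_3$, where
\begin{gather*}
\Sigma_1=\sum_{x,y}\Ed\mathcal N,\qquad\Sigma_2=\sum_{x,y}\Ed[\mathcal N;X\lr X'+x],\\
\Sigma_3=\sum_{x,y}\Pd(\mathcal N\geq2,\ K\cap K^x=\emptyset).
\end{gather*}
By the Harris inequality and Lemma \ref{pieces}(ii),
\[\Sigma_1\geq\sum_{i\neq j}\Ed[F(\ell^i)F(\ell^j)]\geq(1-\eps_k)q(q-1)(\Ed W)^2.\]
By \eqref{sup}, the inequality $2ww'\leq w^2+w'^2$ and symmetry,
\[\Sigma_2\leq C_kv_n\sum_x\Ed[W^2;X\lr X'+x]=C_kv_n\Ed[W^3].\]

If $\mathcal N\geq2$, then two pieces meet $K$ or two pieces meet $K^x$. By symmetry it suffices to treat the first case. Let $M$ be the number of $y$ such that two pieces of $\ell+y$ meet $K$. On the event $K\cap K^x=\emptyset$, the walk $X'+x$ is joined to $\ell+y$ by loops avoiding $K$. So (D) gives $\Sigma_3\leq2\Ed[MF(\ell)]$. By \eqref{sup}, $\Ed[M\mid K]\leq C_kv_nW^2$. Since $M\leq|K-\ell|$, cutting $\ell$ into pieces gives $\Ed[MF(\ell)^2\mid K]\leq C_kW(\Ed W)^2$. By the Cauchy--Schwarz inequality,
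\[q^2\Sigma_3\leq C_k\big(v_n\Ed[W^3]\big)^{1/2}\,\Ed W\leq\tfrac1k(\Ed W)^2+C_k'v_n\Ed[W^3].\]
We conclude using $\Ed W=n^2S$, $\Ed[W^3]=n^4S_3$ and $\lambda n^2\leq\beta$.
\end{proof}

\section{The branching number}
Fix $0<\delta\leq1/100$. Then fix $k$ large enough that $\eps_k\leq\delta^3$ and
\begin{equation}\label{ratio}
b(s_r)/b(s_{r+1})\geq2^{(1-\delta)/2}\quad(r\geq1),\qquad b(1)/b(s_1)\geq100.
\end{equation}
By the local limit theorem, this can be done uniformly in $L$. The statements below hold when $L$ is large enough in terms of $\delta$ and $k$. Constants $C_k$ may also depend on $\delta$.

The \emph{branching number} is $u(s)=b(s)S(s)$. For the equation $S'=\beta S^2$, the value $u=1$ is an unstable fixed point. We show that it approximately separates the two phases.

\subsection{Moment estimates}
\begin{lem}\label{moments}
If $u\leq1+\delta$ on $[1,s)$, then at time $s$
\[S_2\leq Cb^{-4},\quad S_3\leq Cb^{-7},\quad V\leq CL^2b^{-3},\quad\psi\leq Cb^{-1-2\delta},\quad\chi_s\leq Cb^{-1-4\delta}.\]
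\end{lem}
\begin{proof}
Suppose that $f(1)\leq1$, that $f'\leq a\beta f/b+C\beta b^{-m-1}$ with $0\le a\leq m-1/4$, and that $f$ increases by at most $Cb^{-m}$ at the end of each stage. Then $(b^af)'\leq C\beta b^{a-m-1}$. Integrating, and summing the jumps as a geometric series, gives $f\leq Cb^{-m}$.

In Proposition \ref{upper} we have $(1+\eps_k)S\leq(1+2\delta)/b$ and $n\leq t\leq Cb^{-2}$. Apply the preceding observation successively to $S_2$, $S_3$ and $V/L^2$, with $(a,m)=(3.1,4)$, $(4.1,7)$ and $(2.6,3)$. The last two bounds follow by direct integration.
\end{proof}

Recall that $v_n\leq C_kL^{-5}b^5$. Suppose that $u\geq1/2$, $S_2\leq Ab^{-4}$ and $S_3\leq Ab^{-7}$. If $L$ is large in terms of $k$ and $A$, Proposition \ref{lower} gives
\begin{equation}\label{flow}
S'\geq(1-2\eps_k)\beta S^2,\qquad S(s_r)\geq(1-2\eps_k)S(s_r-).
\end{equation}

\begin{lem}\label{below}
If $u(s)\leq1-\delta$ for some $s$, then $\chi(\alpha)\leq\chi_s+C_\delta b(s)\psi(s)^2<\infty$.
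\end{lem}
\begin{proof}
By Proposition \ref{upper}, at all later times
\[\frac1S\geq\frac{b(s)}{1-\delta}-(1+\eps_k)b(s)\geq\frac\delta2b(s).\]
Thus $s_*=\infty$ and $\int_s^\infty\beta S\leq2/\delta$. Integrate the inequalities for $\psi$ and $\chi_s$, and use $\chi(\alpha)=\lim_{s\to\infty}\chi_s$.
\end{proof}

\subsection{A criterion for percolation}
Let $T$ be the first time at which $u\geq1+\delta$. If $s_*<\infty$, then $T<s_*$.

\begin{proposition}\label{above}
If $T<\infty$, then $\theta(\alpha)\geq c_k/T$.
\end{proposition}
\begin{proof}
We shall choose a large real $U\geq3$, then a large integer $M$, and finally $L$. None of these choices depends on $\alpha$ or $T$.

\emph{Step 1: the branching number reaches $U$.} Since $u$ has no upward jumps, $1+\delta\leq u(T)\leq2$. Set $x=1-2\eps_k-1/u$, so that $x(T)\geq\delta/2$. As long as $1\leq u\leq U$, and during any fixed number of stages after $T$, Lemma \ref{moments}, Proposition \ref{upper} and Gr\"onwall's lemma bound $b^4S_2$ and $b^7S_3$ independently of $L$ and $T$. So \eqref{flow} holds there for large $L$.

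Consequently $x'\geq(\beta/b)x$, and $x$ decreases by at most $3\eps_k$ at the end of a stage. By \eqref{ratio}, $x$ stays above $\delta/4$, which keeps $u$ above $1$. Each complete stage, including its final jump, multiplies $x$ by at least $1.3$. As $x<1$, the function $u$ reaches $U$ at a time $T'\leq C_kT$, where $C_k$ does not depend on $U$.

Let $I(s)=\int_T^s\beta S$. On $[T,T']$ we have
\[c_kS(T)e^{(1-2\eps_k)I}\leq S\leq S(T)e^{(1+\eps_k)I}.\]
In particular $e^{(1-2\eps_k)I(T')}\leq C_kU$. Lemma \ref{moments} gives $V(T)\leq CL^2TS(T)$, so Proposition \ref{upper} yields $V\leq C_kL^2TS(T)e^{5I/2}$. Therefore, at time $T'$,
\begin{equation}\label{atU}
\Ed W\geq cUn^{5/2},\qquad\Ed[W^2]\leq C_{k,U}n^5,\qquad Y\leq C_kL^2nU^{8/5}S.
\end{equation}

\emph{Step 2: localisation in a box.} We work with $\Lc^{T'}$. Let $D=\lceil C_k'U^{4/5}\rceil$, $N=D^2n$ and $R=L\sqrt N$. We take $C_k'$ so large that $D^2\geq2k$ and $4Y/R^2\leq S/2$. The diameter of a chain is at most twice its radius, so Markov's inequality gives $Q_R(n,n)\geq\Ed W/2$. By \eqref{convert} and \eqref{atU},
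\[Q_R(N,N)\geq D^4\,\Ed W/4\quad\text{for large }L.\]
By \eqref{confine}, there is an absolute constant $A_0$ such that half of $Q_R(N,N)$ remains if both walks are required to have diameter at most $A_0R$.

Let $\Lambda$ be the cube of radius $\lceil(2A_0+2)R\rceil$ centred at $0$. Let $\pi$ be the law of a walk with $N$ points, started uniformly in $\Lambda$ and conditioned to stay in $\Lambda$. The conditioning event has probability at least $c$. Let $f(K)$ be the $\pi$-probability of meeting $K$. Let $\Cc_\Lambda$ denote the clusters formed by the loops of $\Lc^{T'}$ contained in $\Lambda$. Set $\xi=f(\Cc_\Lambda(\Gamma))$, where $\Gamma$ has law $\pi$.

If the first walk starts in $\Bb_R$, the configurations counted above lie in $\Lambda$. Hence
\begin{equation}\label{xi}
\begin{split}
\Ed\xi&\geq cR^{-5}D^4\,\Ed W\geq c_kU^{1/5}L^{-5},\\
\Ed[\xi^2]&\leq CR^{-10}D^8\,\Ed[W^2]\leq C_{k,U}L^{-10}.
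\end{split}
\end{equation}
Now let $\Gamma_1,\ldots,\Gamma_M$ be independent with law $\pi$, and let $\xi_M=f(\Cc_\Lambda(\Gamma_1\cup\cdots\cup\Gamma_M))$. The probability that $\Gamma$ is connected in $\Lambda$ to both $\Gamma_1$ and $\Gamma_2$ is $\Ed[\xi^2]$. The Bonferroni inequality and (D) give respectively
\[\Ed\xi_M\geq M\,\Ed\xi-M^2\Ed[\xi^2],\qquad\Ed[\xi_M^2]\leq M^2(\Ed\xi)^2+M\,\Ed[\xi^2].\]
Together with \eqref{xi}, this shows that $\xi_M/(M\Ed\xi)-1$ has second moment at most $C_{k,U}(1/M+ML^{-5})$. For $M$ large and then $L$ large, we get
\begin{equation}\label{good}
\Pd(\xi_M\geq M\,\Ed\xi/2)\geq0.999.
\end{equation}

\emph{Step 3: exploration.} Place adjacent disjoint translates $\Lambda_z$ of $\Lambda$, indexed by $z\in\ZZ^2$, with corresponding $\pi_z$ and $f_z$. For an ordered pair of neighbours $(z,z')$, consider the loops with length in $[4N,5N]$ such that $\ell[0,N)\subset\Lambda_z$ and $\ell[2N,3N)\subset\Lambda_{z'}$. These families are disjoint from each other and from $\Lc^{T'}$.

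By the local limit theorem, each of the two arcs joining these pieces has total weight at least $cR^{-5}$. The pairs of pieces therefore form a Poisson process with intensity at least $c_0\alpha\,\pi_z\otimes\pi_{z'}$, where $c_0$ is absolute. We thin it to exactly this intensity. By \eqref{xi} and $\alpha\asymp L^5$, we can choose $U$ so that $c_0\alpha\,\Ed\xi\geq4$.

Start with $M$ independent walks of law $\pi_0$. When a site $z$ has received $M$ walks, let $K_z$ be the union of their clusters in $\Lambda_z$. Call $z$ \emph{good} if $f_z(K_z)\geq M\Ed\xi/2$. Suppose that $z$ is good and that a neighbour $z'$ has not been examined. The number of retained loops of type $(z,z')$ whose first piece meets $K_z$ is Poisson with mean at least $2M$. Their second pieces are independent with law $\pi_{z'}$. If there are at least $M$ of them, give $M$ to $z'$. Otherwise declare $z'$ bad.

Each family of loops is used at most once. By \eqref{good}, for large $M$ each examined site is good with conditional probability at least $0.99$. Comparison with site percolation on $\ZZ^2$, as in \cite[Lemma 1]{GM}, shows that infinitely many good sites are found with probability at least $c$. In that case one of the at most $MN$ vertices of the initial walks lies in an infinite cluster of $\Lc_\alpha$. Thus $MN\theta(\alpha)\geq c$, and $N\leq C_kT$.
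\end{proof}

\begin{proposition}\label{critical}
We have $1\leq\alpha_cB\leq1+\delta$. At $\alpha=\alpha_c$, we have $s_*=\infty$ and $1-\delta\leq u(s)\leq1+\delta$ for all $s\geq1$.
\end{proposition}
\begin{proof}
If $\alpha<\alpha_c$ lies in $[1/(2B),2/B]$, then $T=\infty$ by Proposition \ref{above}. In particular $\alpha B=u(1)<1+\delta$. With \eqref{easy}, this proves the first claim. The bound $u\leq1+\delta$ extends to $\alpha_c$ by monotone convergence. The lower bound follows from Lemma \ref{below}, since $\chi(\alpha_c)=\infty$.
\end{proof}

\subsection{Pivotal loops}
The errors $\eps_k$ prevent a direct comparison of two very close intensities. We compare them by counting pivotal loops.

\begin{lem}\label{thin}
Suppose that $1-\delta\leq u\leq1+\delta$ on $[1,s_r]$ at intensity $\alpha$, where $r\geq1$. If $2^{-(r-1)(1/2-5\delta)}\leq a<1$, then $u(s_r)\leq1-2\delta$ at intensity $(1-a)\alpha$.
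\end{lem}
\begin{proof}
If $A\lr A'$, let $\nu(A,A')$ be the number of loops which belong to every chain from $A$ to $A'$. For $a\in[0,1]$, set
\begin{gather*}
\varphi(A,A')=(1-a)^{\nu(A,A')}\un_{\{A\lr A'\}},\\
\Phi=\frac1{n^2}\sum_y\Ed\varphi(X,X'+y),\qquad z(a,s)=1-\frac\Phi S,
\end{gather*}
with $0^0=1$. The function $\varphi$ is increasing in the loop set and in $A,A'$. The function $z$ is non-decreasing and concave in $a$, and $z(0,s)=0$.

Delete each loop independently with probability $a$. A connection survives with probability at most $\varphi$. Since $(1-3\delta)(1+\delta)\leq1-2\delta$, it is enough to prove
\begin{equation}\label{goal}
z\big(2^{-(r-1)(1/2-5\delta)},s_r\big)\geq3\delta.
\end{equation}

Note that \eqref{flow} holds on $[1,s_r]$. Cut a new loop $\ell$ as in the proof of Proposition \ref{upper}. Let $\mathcal N$ be the number of pairs $(i,j)$, with $i\neq j$ if $n=1$, such that $X+y\lr\ell^i$ and $\ell^j\lr X'+y'$ occur disjointly. If $\mathcal N=0$, then $\ell$ creates no chain between the test walks and $\varphi$ is unchanged.

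Let $E$ be the event that $\ell$ is pivotal for $X+y\lr X'+y'$. It implies $\mathcal N\geq1$. Let $E_1=E\cap\{\mathcal N=1\}$. The indicator of $\{\mathcal N\geq1\}\setminus E_1$ is at most $\mathcal N-\un_E$. By the BK inequality, Lemma \ref{pieces} and \eqref{flow},
\[\frac\lambda{n^2}\sum_{y,y'}\Ed[\mathcal N-\un_E]\leq(1+\eps_k)\beta S^2-S'\leq3\eps_k\beta S^2.\]

On $E_1$, every new chain passes through $\ell$ and uses the same pair $(i,j)$. The new value of $\varphi$ is then at most
\[(1-a)\,\varphi(X+y,\ell^i)\,\varphi(\ell^j,X'+y').\]
The sets $\Cc(X+y)$ and $\Cc(X'+y')$ are disjoint on this event. By (D) and monotonicity, given the walks and $\ell$, the expectation of this product on $E_1$ is at most the product of the expectations. For $i\neq j$ we apply Lemma \ref{pieces}(i). For $i=j$ we bound $\varphi$ by the indicator of connection. This gives $\Phi'\leq\beta((1-a)\Phi^2+5\eps_kS^2)$, and with \eqref{flow},
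\begin{equation}\label{zflow}
\partial_sz\geq\beta S\big(z(1-z)+a(1-z)^2-7\eps_k\big).
\end{equation}

At the end of a stage, let $\mathcal N$ instead be the number of connected pairs of halves of the two test walks. The new $\varphi$ is at most the sum of its values on the four pairs, plus $(\mathcal N-1)_+$. Hence the increase of $\Phi$ is at most the decrease of $S$. By \eqref{flow}, $z$ decreases by at most $5\eps_k$.

For $a=1$, \eqref{zflow} and \eqref{ratio} give $z(1,s_1)\geq1/2$. This proves \eqref{goal} for $r=1$. Suppose that $z(a,s_l)\geq3\delta$ with $1\leq l<r$. While $3\delta\leq z\leq5\delta$, we have $\partial_sz\geq(1-6\delta)\beta Sz$. The integral of $\beta S$ over stage $l$ is at least $(\frac12-\delta)\log2$. Therefore
\[z(a,s_{l+1})\geq3\delta\,2^{1/2-4\delta}-5\eps_k\geq3\delta\,2^{1/2-5\delta}.\]
By concavity, $z(2^{-1/2+5\delta}a,s_{l+1})\geq3\delta$. Now \eqref{goal} follows by induction.
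\end{proof}

\section{Critical exponents}
We now prove Theorem \ref{main}. Take $\delta$ small compared with $\eps$, and then $k$ and $L$ as in Section 4. In this section constants may depend on $\delta$, $k$ and $L$. We write $\Cc_s$ for clusters in $\Lc^s$, with $s$ an integer, and $\Cc$ for clusters in the full loop set. Unless stated otherwise, $\alpha=\alpha_c$. By Lemma \ref{moments} and Proposition \ref{critical},
\begin{equation}\label{chis}
\chi_s\leq Cs^{1/2+2\delta},\qquad b(s)\psi(s)^2\leq Cs^{1/2+2\delta}.
\end{equation}

\subsection{Upper bounds at the threshold}
The loops of length $t$ through a given vertex have intensity at most $\alpha p_t(0)$. Hence, for any $\alpha\leq2/B$,
\begin{equation}\label{differ}
\Pd(\Cc(0)\neq\Cc_s(0))\leq\chi_s\sum_{t>s}\alpha p_t(0)\leq C\chi_ss^{-3/2}.
\end{equation}
Thus $\Pd(|\Cc(0)|\geq m)\leq C\chi_s(s^{-3/2}+1/m)$. Taking $s=\lceil m^{2/3}\rceil$ proves the upper bound in \eqref{vol}.

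Let $\tau_s(x)=\Pd(x\in\Cc_s(0))$. Cutting a chain at one of its longest loops gives
\[\Pd(0\lr x)\leq\tau_s(x)+\sum_{t>s}(\tau_t*J_t*\tau_t)(x).\]
By \eqref{J} and \eqref{heat}, the sum of $J_t$ over any translate of $\Bb_R$ is at most
\[Ct^{-5/2}\sum_{i\geq1}\min(1,R^5i^{-5/2})\leq Ct^{-5/2}R^2.\]
With $s=\lceil R^2\rceil$, the sum in \eqref{two} is therefore at most
\[\chi_s+CR^2\sum_{t>s}\chi_t^2t^{-5/2}\leq CR^{1+8\delta}.\]

For \eqref{arm}, let $s\geq2$ and $\tilde J(z)=|z|\sum_{t\leq s}J_t(z)$. Along a chain from $0$ to $x$ we have $|x|\leq\sum_i|x_i-x_{i-1}|$. So the Mecke formula and the BK inequality give $|x|\tau_s(x)\leq(\tau_s*\tilde J*\tau_s)(x)$. By Lemma \ref{walk}, $\sum_z|z|^m\tilde J(z)\leq C_ms^{m/2}\log s$ for $m\geq0$. The moments $M_m=\sum_x|x|^m\tau_s(x)$ thus satisfy
\[M_{m+1}\leq C_m\chi_s\,(M_m+\chi_ss^{m/2})\log s.\]
By induction, $M_m\leq C_m\chi_ss^{m(1/2+3\delta)}$. Choose $s$ so that $s^{1/2+4\delta}$ is of order $R$. Markov's inequality with $m$ large gives $\Pd(\Cc_s(0)\not\subset\Bb_R)\leq C/s$. By \eqref{differ}, the probability in \eqref{arm} is at most $Cs^{-1+2\delta}\leq CR^{-2+20\delta}$.

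\subsection{Behaviour near the threshold}
Let $0<a\leq1$. The intensities $\alpha_c\pm a$ lie in $[1/(2B),2/B]$. Let $r$ be the smallest positive integer such that $2^{-(r-1)(1/2-5\delta)}\leq a/(\alpha_c+1)$. Then
\[s_r\leq Ca^{-1/(1/2-5\delta)}.\]

The lower bound in \eqref{chi} is contained in \eqref{easy}. By Lemma \ref{thin}, $u(s_r)\leq1-2\delta$ at intensity $\alpha_c-a$. Lemma \ref{below}, \eqref{chis} and monotonicity in $\alpha$ give $\chi(\alpha_c-a)\leq Cs_r^{1/2+2\delta}$. This is the upper bound in \eqref{chi}.

At intensity $\alpha_c+a$ we have $u\geq1-\delta$ by monotonicity. If $T>s_r$ at this intensity, Lemma \ref{thin} gives $u(s_r)\leq1-2\delta$ at $\alpha_c$, which contradicts Proposition \ref{critical}. So $T\leq s_r$, and $\theta(\alpha_c+a)\geq c/s_r$ by Proposition \ref{above}. This is the lower bound in \eqref{theta}.

For the upper bound we may assume that $a$ is small. By \eqref{chis}, we can choose $s$ of order $a^{-1/(1/2+2\delta)}$ with $aB\chi_s\leq1/2$. By (P), raising the intensity by $a$ at most doubles $\chi_s$. Then \eqref{differ} gives $\theta(\alpha_c+a)\leq Cs^{-1+2\delta}\leq Ca^{2-12\delta}$.

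\subsection{Strict lower bounds at the threshold}
It remains to prove the lower bounds in \eqref{arm}--\eqref{vol}. We show that the weight of a cluster per step of the test walk decreases by a fixed fraction at every scale.

Let $h_n(y,K)=\Pd(X[0,n]+y\text{ meets }K)$ and $\bar w_n(K)=w_{n+1}(K)=\sum_yh_n(y,K)$. Viewing a walk of $2n$ steps from its midpoint gives
\begin{equation}\label{mid}
\bar w_{2n}(K)=2\bar w_n(K)-\sum_yh_n(y,K)^2.
\end{equation}

Let $n=2^r$ with $r\geq1$. At time $s_r=kn$, Proposition \ref{critical} and Lemma \ref{moments} give $\Ed W\geq cn^{5/2}$ and $Y\leq CnS$. Markov's inequality yields $Q_{C\sqrt n}(n,n)\geq cn^{5/2}$. By \eqref{confine}, there is then a constant $A$ such that, with $\Bb=\Bb_{A\sqrt n}$ and for all $s\geq kn$,
\begin{equation}\label{rsw}
\Ed\Big[\sum_{y\in\Bb}h_n\big(y,\Cc_s(X)\cap\Bb\big);\ X\subset\Bb\Big]\geq cn^{5/2}.
\end{equation}
Say that a set $K$ is \emph{thick at $x$} if
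\[\sum_{y\in x+\Bb}h_n\big(y,K\cap(x+\Bb)\big)^2\geq c_1n^{5/2}.\]
The sum in \eqref{rsw} is at most $|\Bb|\leq Cn^{5/2}$. So for $c_1$ small enough, \eqref{rsw} and the Cauchy--Schwarz inequality give
\begin{equation}\label{thick}
\Pd(X\subset\Bb\text{ and }\Cc_s(X)\text{ is thick at }0)\geq c.
\end{equation}

\begin{lem}\label{gain}
There are constants $c_2\in(0,1)$, $A_2$ and $n_0$ such that the following holds. Let $n=2^r\geq n_0$, $s\geq kn$ and $R>0$. Let $K$ be a finite set and $\Kc=\Cc_s(K)$. Then
\[\Ed\bar w_{2n}(\Kc\cap\Bb_R)\leq(2-c_2)\,\Ed\bar w_n(\Kc\cap\Bb_{R+A_2\sqrt n}).\]
\end{lem}
\begin{proof}
Let $A_1$ be a large constant, $A_2=A_1+A$ and $R'=R+A_2\sqrt n$. Set
\[x=\Ed\bar w_n(\Kc\cap\Bb_R),\qquad x'=\Ed\bar w_n(\Kc\cap\Bb_{R'}).\]
The left-hand side in the statement is at most $2x$, so we may assume that $x>x'/2$.

Let $\mathcal S$ be the set of loops with length in $[4n,5n]$ and diameter at most $A_1\sqrt n$. Partition $\ZZ^5$ into cubes $\Delta$ of side $\lceil\sqrt n\rceil$. Let $N_\Delta$ be the number of loops $\ell\in\Lc^s\cap\mathcal S$ based in $\Delta$ which meet $\Kc\cap\Bb_R$, where $\Kc$ is computed without $\ell$. Let $N'_\Delta$ count those for which, in addition, $\Cc_s(\ell[2n,3n))$ computed without $\ell$ is thick at $\ell(2n)$.

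\emph{First moment.} Let $H(\Gamma)=\Ed|(\Kc\cap\Bb_R)-\Gamma|$. This is a size with $\Ed H(X[0,n])=x$. For a path $\Gamma$ starting at $y$, set
\[\vartheta(\Gamma)=\un_{\{\Gamma\subset y+\Bb\}}\,\Pd(\Cc_s(\Gamma)\text{ is thick at }y).\]
By the Mecke formula and the Harris inequality,
\[\sum_\Delta\Ed N'_\Delta\geq\sum_{t=4n}^{5n}\frac{\alpha p_t(0)}t\,\Ed\big[H(\ell[0,n])\,\vartheta(\ell[2n,3n));\ \diam\ell\leq A_1\sqrt n\big],\]
where $\ell$ is a bridge of length $t$. For large $n$, the density \eqref{density} of the two pieces is bounded below when their diameters are at most a given multiple of $\sqrt n$. By \eqref{confine} and \eqref{thick}, the expectation without the restriction on $\diam\ell$ is at least $cx$. By the Cauchy--Schwarz inequality and Lemma \ref{kac}, the restriction removes at most $Cx/A_1$. Fixing $A_1$ large, we obtain
\[\sum_\Delta\Ed N'_\Delta\geq cn^{-5/2}x.\]

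\emph{Second moment.} Cutting a loop of $\mathcal S$ into five pieces gives
\begin{equation}\label{five}
\sum_{\ell\in\mathcal S}\alpha\mu(\ell)\,\Pd(\ell\text{ meets }\Kc\cap\Bb_{R'})\leq Cn^{-5/2}x'.
\end{equation}
This bounds $\sum_\Delta\Ed N_\Delta$. Now add two loops of $\mathcal S$ to the process, and suppose that both are counted by $N_\Delta$. Both meet $\Bb_R$, so both lie in $\Bb_{R'}$. At least one of them meets the original set $\Kc$, since otherwise adding either would leave $\Kc$ unchanged. The loops of $\mathcal S$ based in $\Delta$ have total intensity at most $C$. By the Mecke formula for pairs and \eqref{five},
\[\sum_\Delta\Ed[N_\Delta^2]\leq Cn^{-5/2}x'.\]

Since $N'_\Delta\leq N_\Delta$, the Cauchy--Schwarz inequality gives
\[\sum_\Delta\Pd(N'_\Delta\geq1)\geq cn^{-5/2}x^2/x'\geq c'n^{-5/2}x'.\]
If $N'_\Delta\geq1$, then $\Kc\cap\Bb_{R'}$ is thick at a point within distance $A_1\sqrt n$ of $\Delta$. Each vertex is within distance $A_2\sqrt n$ of a bounded number of cubes. Hence $\Ed\sum_yh_n(y,\Kc\cap\Bb_{R'})^2\geq c_2x'$. The lemma follows from \eqref{mid} applied to $\Kc\cap\Bb_{R'}$.
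\end{proof}

We can now prove the three lower bounds. Define $\zeta\in(0,1)$ by $2^{1-\zeta}=2-c_2$. Let $N$ be a large power of $2$, and put $R=\sqrt N$, $s=kN$ and $X=X[0,N)$. Apply Lemma \ref{gain} with $K=X$, starting from the ball $\Bb_{AR}$, for $n=N/2,N/4,\ldots$ down to $n_0$. The radius grows by $O(R)$ in total, and $\bar w_n\leq(n+1)|\cdot|$ at the last scale. With \eqref{rsw} at scale $N$, this gives a constant $A_3$ such that
\begin{equation}\label{big}
\Ed\big[|\Cc_s(X)\cap\Bb_{A_3R}|;\ X\subset\Bb_{AR}\big]\geq cN^{5/2}N^{-1+\zeta}=cR^{3+2\zeta}.
\end{equation}

The set $\Cc_s(X)$ is a union of clusters. To obtain a single cluster, we replace $X$ by a piece of a loop. The loops with length in $(s,2s]$ based in $\Bb_R$ are independent of $\Lc^s$, and their total intensity is of order $1$. If there is exactly one such loop $\ell$ and its diameter is at least $R$, let $K^*$ be its cluster in the full loop set. Otherwise let $K^*=\emptyset$.

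Consider the event that $\ell[0,N)\subset\ell(0)+\Bb_{AR}$ and $R\leq|\ell(2N)-\ell(0)|\leq2R$. By the local limit theorem, the law of the shape of $\ell[0,N)$ on this event is at least $c$ times that of $X$ on $\{X\subset\Bb_{AR}\}$. So, with $\Bb'=\Bb_{(A_3+1)R}$, \eqref{big} yields
\[\Ed|K^*\cap\Bb'|\geq m_R:=cR^{3+2\zeta}.\]
The set $K^*$ is either empty or a single cluster of diameter at least $R$. By translation invariance,
\begin{align*}
|\Bb'|\ \Pd(\diam\Cc(0)\geq R)&\geq m_R,\\
|\Bb'|\sum_{|x|\leq2(A_3+1)R}\Pd(0\lr x)&\geq\Ed[|K^*\cap\Bb'|^2]\geq m_R^2,\\
|\Bb'|\ \Pd(|\Cc(0)|\geq m_R/2)&\geq\Ed\big[|K^*\cap\Bb'|;\ |K^*|\geq m_R/2\big]\geq m_R/2.
\end{align*}
Since $|\Bb'|\leq CR^5$ and $R\leq Cm_R^{1/3}$, the lower bounds in \eqref{arm}--\eqref{vol} hold along geometric sequences, with $\zeta_L=2\zeta/3$. Monotonicity extends them to all $R$ and $m$. This proves Theorem \ref{main}.\qed

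\appendix
\section{}
\begin{lem}\label{walk}
Let $\sigma^2\asymp L^2$ be the variance of one coordinate of a step, and let $\phi$ be the standard Gaussian density on $\mathbb R^5$. For $L$ larger than an absolute constant, \eqref{heat} holds, and
\[\sup_x\big|(\sigma^2t)^{5/2}p_t(x)-\phi\big(x/(\sigma\sqrt t)\big)\big|\longrightarrow0\quad\text{as }t\to\infty,\]
uniformly in $L$. If $\Gamma$ is a walk or a bridge of length $t$, then $\Ed[(\diam\Gamma)^m]\leq C_m(L^2t)^{m/2}$.
\end{lem}
\begin{proof}
Put $l=2L+1$. The characteristic function of a step is
\[\hat p(\xi)=\frac1{l^5-1}\Big(\prod_{i=1}^5\frac{\sin(l\xi_i/2)}{\sin(\xi_i/2)}-1\Big),\qquad\xi\in[-\pi,\pi]^5.\]
It satisfies
\[|\hat p(\xi)|\leq1-c\min(1,L^2|\xi|^2),\qquad\hat p(\xi)=1-\tfrac12\sigma^2|\xi|^2+O(L^4|\xi|^4),\]
and $\int\hat p^{\,2}=(2\pi)^5p_2(0)\leq CL^{-5}$.

In the Fourier inversion formula for $p_t$ with $t\geq2$, the region $|\xi|>1/L$ contributes at most $C(1-c)^{t-2}L^{-5}$. In the other region, substitute $\xi=\xi'/(\sigma\sqrt t)$. Then $|\hat p|^t\leq e^{-c|\xi'|^2}$, and $\hat p^{\,t}$ converges to $e^{-|\xi'|^2/2}$, uniformly in $L$ and locally uniformly in $\xi'$. This proves the local limit theorem and the upper bound in \eqref{heat}, the case $t=1$ being obvious. It also proves the lower bound for large $t$. For bounded $t\geq2$, the lower bound follows by requiring $0<\|X_i\|_\infty\leq L/2$ for $1\leq i<t$.

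For a walk, the moment bound follows from the maximal form of Hoeffding's inequality. By \eqref{density} and \eqref{heat}, the first $\lfloor t/2\rfloor$ steps of a bridge have bounded density with respect to those of a walk. The same holds for the last $\lfloor t/2\rfloor$ steps. These two parts cover all the vertices of the bridge.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M. Aizenman and D. J. Barsky, \emph{Sharpness of the phase transition in percolation models}, Comm. Math. Phys. \textbf{108} (1987).
\bibitem{AN} M. Aizenman and C. M. Newman, \emph{Tree graph inequalities and critical behavior in percolation models}, J. Stat. Phys. \textbf{36} (1984).
\bibitem{vdB} J. van den Berg, \emph{A note on disjoint-occurrence inequalities for marked Poisson point processes}, J. Appl. Probab. \textbf{33} (1996).
\bibitem{BDKM} V. Betz, A. Drewitz, A. Klippel and C. M\"onch, \emph{(Non-)coincidence of critical parameters for Poisson zoos and loop soup percolation on $\ZZ^d$, $d>4$, and $\mathbb T_d$, $d\geq3$}, arXiv:2608.11198.
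\bibitem{CD} Z. Cai and J. Ding, \emph{One-arm probabilities for metric graph Gaussian free fields below and at the critical dimension}, arXiv:2406.02397.
\bibitem{CDPR} C. Chalhoub, A. Drewitz, A. Pr\'evost and P.-F. Rodriguez, \emph{Universality classes for percolation models with long-range correlations}, preprint (2024).
\bibitem{Chang} Y. Chang, \emph{Supercritical loop percolation on $\ZZ^d$ for $d\geq3$}, Stochastic Process. Appl. \textbf{127} (2017).
\bibitem{CDL} Y. Chang, H. Du and X. Li, \emph{Percolation threshold for metric graph loop soup}, arXiv:2304.08225.
\bibitem{CS} Y. Chang and A. Sapozhnikov, \emph{Phase transition in loop percolation}, Probab. Theory Related Fields \textbf{164} (2016).
\bibitem{DPR} A. Drewitz, A. Pr\'evost and P.-F. Rodriguez, \emph{Critical exponents for a percolation model on transient graphs}, Invent. Math. \textbf{232} (2023).
\bibitem{Gao} Y. Gao, \emph{On loop-soup clusters in three dimensions and higher}, arXiv:2610.38510.
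\bibitem{GM} G. R. Grimmett and J. M. Marstrand, \emph{The supercritical phase of percolation is well behaved}, Proc. Roy. Soc. London Ser. A \textbf{430} (1990).
\bibitem{H1} T. Hutchcroft, \emph{Critical cluster volumes in hierarchical percolation}, arXiv:2211.05686.
\bibitem{H2} T. Hutchcroft, \emph{Critical long-range percolation I: High effective dimension}, arXiv:2508.18807.
\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2018.
\bibitem{LW} G. F. Lawler and W. Werner, \emph{The Brownian loop soup}, Probab. Theory Related Fields \textbf{128} (2004).
\bibitem{LJ} Y. Le Jan, \emph{Markov paths, loops and fields}, Lecture Notes in Math. 2026, Springer, 2011.
\bibitem{LJL} Y. Le Jan and S. Lemaire, \emph{Markovian loop clusters on graphs}, Illinois J. Math. \textbf{57} (2013).
\bibitem{Lupu} T. Lupu, \emph{From loop clusters and random interlacements to the free field}, Ann. Probab. \textbf{44} (2016).
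\bibitem{MS} L. Makowiec and A. Sapozhnikov, \emph{Critical curve of loop percolation on the $d$-regular tree}, arXiv:2606.27520.
\bibitem{Vogel} Q. Vogel, \emph{$1+o(1)$ asymptotics for loop percolation in five and higher dimensions}, arXiv:2508.09291.
\end{thebibliography}
\end{document}
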